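\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}

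\begin{document}

\title{Jarn\'{\i}k-type Asymptotics in All Dimensions and for All Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the set of $m\times n$ matrices which are badly approximable,
with respect to arbitrary positive weights, with approximation constant at
least $\ka$. Put $d=m+n$. We show that the Hausdorff codimension of this set
is a polynomial in $\ka$ of degree at most $d-1$, plus an explicit nonzero
multiple of $\ka^d\log^{d-1}(1/\ka)$, plus $O(\ka^d\log^{d-2}(1/\ka))$.
For $d=2$ this is Hensley's formula. For $d\ge3$ only the linear term was
known, by a theorem of Simmons, and only for equal weights.
The proof identifies the codimension, up to an error smaller than every power
of $\ka$, with an escape rate in the space of lattices divided by the largest
expansion rate.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

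\subsection{Introduction}
For $\ka>0$ let $\Bad_1(\ka)$ be the set of real numbers $x$ such that
$q|qx-p|\ge\ka$ for all $p\in\Z$ and $q\in\N$. These sets exhaust the badly
approximable numbers as $\ka\to0$. Jarn\'{\i}k \cite{Jarnik} proved that their
Hausdorff dimension, denoted by $\dim$, tends to one, and he bounded the
defect from both sides. Hensley determined its first two terms.

\begin{theorem}[\cite{Hensley}; see \cite{Simmons}, Section 1.3, for this form]
\label{ThmHensley}
As $\ka\to0$,
\[
 \dim\Bad_1(\ka)=1-\frac6{\pi^2}\,\ka-\frac{72}{\pi^4}\,\ka^2\log\frac1\ka+O(\ka^2).
\]
\end{theorem}

\noindent For numbers with bounded partial quotients, further terms were found
in \cite{DFSU}. These results rest on continued fractions. The purpose of this
paper is to extend Theorem \ref{ThmHensley} to weighted systems of linear forms.

Let $m,n\in\N$ and $d=m+n$. Fix \emph{weights} $r_1\ge\dots\ge r_m>0$ and
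$s_1\ge\dots\ge s_n>0$ with $\sum r_i=\sum s_j=1$, and write
$\|y\|_s=\max_j|y_j|^{1/s_j}$ for $y\in\R^n$. Given $\e\in(0,1]^m$ and a real
matrix $A\in M_{m,n}$, consider the system
\begin{equation}\label{System}
 |(Aq-p)_i|<\e_i\,\|q\|_s^{-r_i}\quad(1\le i\le m),\qquad
 p\in\Z^m,\ q\in\Z^n\setminus\{0\}.
\end{equation}
Let $\Bad(\e)$ be the set of $A$ for which it has no solution, and
$\Bad^*(\e)\supset\Bad(\e)$ the set of $A$ for which it has finitely many.
Throughout,
\[
 \ka=\e_1\cdots\e_m,\qquad L=\log(1/\ka).
\]
The usual set $\Bad_{r,s}(\ka)$ of weighted badly approximable matrices with
constant $\ka$ is $\Bad(\e)$ with $\e_i=\ka^{r_i}$.

For $n=1$ and equal weights, Weil \cite[Theorem 1.2]{Weil} proved
\begin{equation}\label{WeilBounds}
 \frac{\ka^{m+1}}{L}\ll m-\dim\Bad_{r,s}(\ka)\ll\frac{\ka^{1/(2m)}}{L},
\end{equation}
and he obtained bounds for weighted vectors as well. Broderick and Kleinbock
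\cite{BK} treated matrices and improved the left side to $\ka/L$. Simmons
\cite{Simmons} then showed, for equal weights and arbitrary norms, that the
codimension is asymptotic to an explicit multiple of $\ka$; his theorem has no
quantitative error term. For general weights, Kleinbock and Mirzadeh
\cite[Theorem 1.4]{KMi} proved that the codimension is $\gg\ka/L$, and they
conjectured that the logarithm can be removed \cite[Section 9.1]{KMi}. The
first-order asymptotics for general weights are listed as unknown in the recent
paper of Yang and Zhu \cite{YZ}.

\subsection{The main results}
Put $\lambda=r_1+s_1$. For $1\le k<d$ let $\omega_k>0$ be the sum of the $k$
largest among the numbers $s_1,\dots,s_n,-r_1,\dots,-r_m$.

\begin{theorem}\label{ThmMain}
There are real numbers $a_1,\dots,a_{d-1}$, depending only on the weights, with
\[
 a_1=\frac{2^{d-1}}{\zeta(d)},\qquad\text{and}\qquad a_2>0\ \text{ if }d\ge3,
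\]
such that, as $\ka\to0$ and uniformly in $\e$, both $\Bad(\e)$ and $\Bad^*(\e)$
have Hausdorff dimension
\[
 mn-\frac1\lambda\left(\sum_{k=1}^{d-1}a_k\ka^k
 +\frac{(-a_1\ka)^d\,L^{d-1}}{(d-1)!\,\omega_1\cdots\omega_{d-1}}\right)
 +O(\ka^dL^{d-2}).
\]
\end{theorem}

\noindent For $d=2$ we have $\lambda=2$, $\omega_1=1$ and $a_1=12/\pi^2$, and we
recover Theorem \ref{ThmHensley} with its error term. In general, Hensley's
logarithm first appears at order $\ka^d$. The $a_k$ are limits of
finite-dimensional integrals; see Lemma \ref{LemCoeff}.

The first two terms already prove the conjecture of Kleinbock and Mirzadeh for
$\Bad_{r,s}(\ka)$, and they give the exact order of the error in Simmons'
theorem for the supremum norms.

\begin{corollary}
If $d\ge3$, then for all weights
\[
 mn-\dim\Bad_{r,s}(\ka)=\frac{2^{d-1}}{\zeta(d)\,(r_1+s_1)}\,\ka
 +\Big(\frac{a_2}{r_1+s_1}+o(1)\Big)\ka^2,\qquad a_2>0 .
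\]
\end{corollary}

\noindent Thus the codimension in \eqref{WeilBounds} equals
$\frac{m2^m}{(m+1)\zeta(m+1)}\ka+O(\ka^2)$ when $m\ge2$. The weighted sets of
\cite[Section 3.1]{Weil} are normalized differently. They are the case $n=1$,
$\e_i=c^{1+r_i}$, $\ka=c^{m+1}$ of Theorem \ref{ThmMain}.

Theorem \ref{ThmMain} is deduced from a dynamical statement which holds to all
orders. Let $X=\SL_d(\R)/\SL_d(\Z)$ be the space of unimodular lattices, with
its invariant probability measure $\mu$. For an interval $I$ put
\[
 H(I)=\{(x,y)\in\R^m\times(\R^n\setminus\{0\}):\ \log\|y\|_s\in I,\
 |x_i|<\e_i\|y\|_s^{-r_i}\text{ for all }i\}.
\]
Let $P_t$ be the measure of the set of lattices without a primitive vector in
$H([0,t))$. It depends on $\e$ only through $\ka$, because two regions with the
same $\ka$ differ by a diagonal matrix of determinant one.

\begin{theorem}\label{ThmEscape}
For every $N\in\N$ there is $C_N$ such that, for all sufficiently small $\ka$
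and all integers $t$ with $C_NL\le t\le\ka^{-1/2}$, both $\Bad(\e)$ and
$\Bad^*(\e)$ have Hausdorff dimension
\[
 mn-\frac1\lambda\log\frac{P_t}{P_{t+1}}+O_N(\ka^N).
\]
\end{theorem}

\subsection{Further remarks}
It is natural to ask whether, for fixed small $\ka$, the codimension is exactly
$-\lambda^{-1}\lim_{t\to\infty}t^{-1}\log P_t$. We do not prove this, nor do we
determine the terms $\ka^dL^j$ with $j\le d-2$. Unlike \cite{Simmons}, we
consider only (weighted) supremum norms.

Several ideas below have precedents. Effective equidistribution was applied to
this problem in \cite{BK,KMi}. The relation between dimension and escape rate
is known for conformal repellers \cite{FP}, and the role of the largest rate
$\lambda$ is the one suggested by Falconer's formula for self-affine sets
\cite{Falconer}. The induction in our lower bound is in the spirit of Peres and
Schlag \cite{PS}. Inclusion--exclusion for random lattices goes back to Rogers
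and Schmidt \cite{Rogers,Schmidt58}, and we combine it with Whitney's broken
circuits \cite{Whitney}. For related Poisson laws see \cite{BG}.

\medskip
\emph{Outline of the paper.} Section \ref{SecEscape} proves Theorem
\ref{ThmEscape}. In Section \ref{SecExpansion} we expand $P_t$ according to the
rank of sublattices and deduce Theorem \ref{ThmMain}.

\section{The Dimension and the Escape Rate}\label{SecEscape}

We first describe the idea. The matrices for which \eqref{System} has no
solution with $\|q\|_s<e^t$ form, roughly, a union of boxes with sides
$e^{-(r_i+s_j)t}$. Their total volume decays like $\theta^t$ for some $\theta$
close to $1$. Covering them by cubes of side $e^{-\lambda t}$ bounds the
dimension above by $mn+\lambda^{-1}\log\theta$. This is sharp if the survivors
are spread evenly along the long sides of the boxes. To ensure that, we show
that the same $\theta$ governs survival on most segments in the direction of
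the entry $A_{11}$, and we discard the other segments.

\subsection{The framework}
Fix an integer $N\ge2$. In this section constants depend only on the weights
and on $N$, and $\ka$ is sufficiently small. We write $\|\cdot\|$ for the
supremum norm of vectors and matrices, and $\lambda_0=r_m+s_n$. Put
\[
 g_t=\diag(e^{r_1t},\dots,e^{r_mt},e^{-s_1t},\dots,e^{-s_nt}),\qquad
 u_A=\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix},\qquad \Lambda_A=u_A\Z^d .
\]
Conjugation by $g_t$ multiplies $A_{ij}$ by $e^{(r_i+s_j)t}$. Let $w_\xi=u_A$,
where $A_{11}=\xi$ and all other entries vanish. For $a\in\R$ define
\[
 \cM_a\varphi(\Lambda)=e^{\lambda a}\int_0^{e^{-\lambda a}}\varphi(w_\xi\Lambda)\,d\xi .
\]
This is a contraction of $L^1(\mu)$, and
$\cM_a(\varphi\circ g_t)=(\cM_{a-t}\varphi)\circ g_t$.

Let $O_j$ be the set of lattices with a primitive vector in $H([j,j+1))$. Then
$O_j=g_{-j}O_0$. Put $S_t=X\setminus(O_0\cup\dots\cup O_{t-1})$, so that
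$P_t=\mu(S_t)$. Since $\vol H([a,b))=2^d\ka(b-a)$, Siegel's mean value theorem
gives $\mu(O_j)\le a_1\ka$. Dividing a solution of \eqref{System} by the gcd of
its coordinates gives another solution. Hence $A\in\Bad(\e)$ if and only if
$\Lambda_A\notin O_j$ for all $j\ge0$. Since $\e_i\ge\ka$, we also have, for
$t\ge0$ and $v=(Aq-p,q)\in\Lambda_A\setminus\{0\}$,
\begin{equation}\label{Short}
 \|g_tv\|<\ka\quad\Longrightarrow\quad
 (p,q)\text{ solves \eqref{System} and }\|q\|_s<e^t .
\end{equation}

We use two known results. There are $\gamma\in(0,1)$, $k_0\in\N$ and $C_0>0$
such that the following hold for smooth $\psi$ on $X$ with bounded derivatives.
\begin{itemize}
\item[{[EM]}] If $\int\psi\,d\mu=0$, then
$|\langle\psi\circ w_\xi,\psi\rangle|\ll\|\psi\|_{C^{k_0}}^2(1+|\xi|)^{-\gamma}$.
\item[{[EE]}] Let $f$ be a smooth function supported in the unit ball of
$M_{m,n}$. If $\Lambda\in X$ has no nonzero vector shorter than $\delta\le1/2$,
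and $t\ge C_0\log(1/\delta)$, then
\[
 \Big|\int f(B)\psi(g_tu_B\Lambda)\,dB-\int f\int\psi\,d\mu\Big|
 \ll\|f\|_{C^{k_0}}\|\psi\|_{C^{k_0}}e^{-\gamma t}.
\]
\end{itemize}
The first is exponential mixing \cite[Theorem 2.1]{KM}. The second is property
(EEP) of the group $\{u_B\}$, proved for all weights in \cite[Section 7]{KMi},
combined with the bound on the injectivity radius in \cite[Proposition 3.5]{KM}.

For $0<\delta\le1$ let $\cB(\delta)=\{z\in\SL_d(\R):\|z^{\pm1}-I\|\le\delta\}$.
For a bounded Borel function $\psi$, let $\psi_\delta(\Lambda)$ be the average
of $\psi(z\Lambda)$ against a standard smooth probability density supported in
$\cB(\delta)$. Then $\int\psi_\delta=\int\psi$ and
$\|\psi_\delta\|_{C^{k_0}}\ll\delta^{-k_0}\|\psi\|_\infty$.

Let $\Sigma(\delta)$ be the set of lattices with a nonzero vector within
distance $\delta$ of the boundary of $H([0,1))$. Uniformly in $\e$, this
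boundary is bounded and lies in boundedly many Lipschitz graphs. Hence, by
Siegel's theorem, for $z\in\cB(\delta)$ and a suitable constant $C$,
\begin{equation}\label{Boundary}
 \mu(\Sigma(\delta))\ll\delta,\qquad
 \one_{O_0}(z\Lambda)\ne\one_{O_0}(\Lambda)\ \Longrightarrow\ \Lambda\in\Sigma(C\delta).
\end{equation}
Note also that $z\Sigma(\delta)\subset\Sigma(C\delta)$, and that
$\|g_jzg_{-j}-I\|\le e^{2j}\delta$ for $j\ge0$.

\subsection{Survival along the fastest direction}

\begin{lemma}\label{LemDecouple}
There is $K\in\N$ with the following property. Let $0\le j\le a$, $b\ge L$ and
$c\ge Kb$ be integers. Let $\cP$ be a Boolean combination of
$O_0,\dots,O_{a-1}$, and $\cC$ one of $O_0,\dots,O_b$. Then
\[
 \big\|\cM_j\big(\one_{\cP}\cdot(\one_{\cC}\circ g_{a+c}-\mu(\cC))\big)\big\|_1\ll\ka^N .
\]
In particular, $\mu(\cP\cap g_{-a-c}\cC)=\mu(\cP)\mu(\cC)+O(\ka^N)$.
\end{lemma}

\begin{proof}
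Put $\varphi=\one_\cC-\mu(\cC)$ and $\cM'=\cM_{a+c/2}$. On functions bounded by
$1$, the operators $\cM_j$ and $\cM_j\cM'$ differ by $O(e^{-\lambda c/2})$
pointwise. For $0\le\xi\le e^{-\lambda(a+c/2)}$, \eqref{Boundary} gives
\[
 \|\one_\cP\circ w_\xi-\one_\cP\|_1\ll\sum_{i<a}e^{\lambda(i-a-c/2)}\ll e^{-\lambda c/2}.
\]
So $\one_\cP$ can be moved outside $\cM'$ at this cost, and the norm in question
is at most
\[
 \|\cM'(\varphi\circ g_{a+c})\|_1+O(e^{-\lambda c/2})
 =\|\cM_{-c/2}\varphi\|_1+O(e^{-\lambda c/2}).
\]
Take $\delta=e^{-(N+2)b}$. By \eqref{Boundary},
$\|\varphi-\varphi_\delta\|_1\ll\delta e^{2b}\le\ka^N$. By [EM],
$\|\cM_{-c/2}\varphi_\delta\|_2^2\ll\delta^{-2k_0}e^{-\gamma\lambda c/2}$.
The claim follows if $K$ is large enough.
\end{proof}

Put $\ell=\lceil(N+1)L/\lambda_0\rceil$. We shall often use that
$x^j\in[\frac12,2]$ whenever $x=1+O(\ka)$ and $|j|\ll L$.

\begin{proposition}\label{PropTheta}
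There are $\theta=1+O(\ka)$ and a positive integer $T\ll L$ such that
\[
 \|\cM_{2\ell}(\one_{S_{t+1}}-\theta\one_{S_t})\|_1\ll\ka^N\qquad\text{for all }t\ge T .
\]
\end{proposition}

\begin{proof}
Put $h_0=0$ and $h_k=(K+1)^k\lceil L\rceil$ for $1\le k\le2N$, and write
$h=h_{2N}\ll L$. For $t\ge h$ define
\[
 B_k(t)=\bigcup_{t-h_{k+1}\le j<t-h_k}O_j,\qquad
 C_k(t)=O_t\cap B_0(t)\cap\dots\cap B_{k-1}(t).
\]
The numbers $p_k=\mu(C_k(t))\le a_1\ka$ do not depend on $t$. The event $C_k(t)$
involves only times in $[t-h_k,t]$. By Lemma \ref{LemDecouple} with
$a=t-h_{k+1}$, $b=\max(h_k,\lceil L\rceil)$ and $c=h_{k+1}-h_k$, it decouples
from all events involving only times in $[0,t-h_{k+1})$. In particular,
\[
 p_{k+2}\le\mu(C_k(t)\cap B_{k+1}(t))\ll\ka Lp_k+\ka^N,
 \qquad\text{so}\qquad p_{2N}\ll\ka^N .
\]
Repeated use of $S_{t-h_k}=S_{t-h_{k+1}}\setminus B_k(t)$ gives
\[
 \one_{S_t}-\one_{S_{t+1}}=\one_{C_0(t)}\one_{S_t}
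 =\sum_{k<2N}(-1)^k\one_{C_k(t)}\one_{S_{t-h_{k+1}}}+\one_{C_{2N}(t)}\one_{S_{t-h}} .
\]
Put $f_t=\cM_{2\ell}\one_{S_t}$. For $t\ge2\ell+h$, Lemma \ref{LemDecouple} yields
\begin{equation}\label{Recursion}
 \Big\|f_t-f_{t+1}-\sum_{k<2N}(-1)^kp_kf_{t-h_{k+1}}\Big\|_1\ll\ka^N .
\end{equation}
By the intermediate value theorem there is $\theta$ with
$|\theta-1|\le4Na_1\ka$ and
\[
 1-\theta=\sum_{k<2N}(-1)^kp_k\theta^{-h_{k+1}} .
\]
Let $D_t=f_{t+1}-\theta f_t$. By \eqref{Recursion}, $D_t$ is within $O(\ka^N)$
in $L^1$ of $\sum_k(-1)^kp_k(\theta^{-h_{k+1}}f_t-f_{t-h_{k+1}})$. Since
$\theta^{-j}f_t-f_{t-j}=\sum_{i=0}^{j-1}\theta^{-i-1}D_{t-j+i}$, we obtain
\[
 \|D_t\|_1\ll\ka L\max_{1\le i\le h}\|D_{t-i}\|_1+\ka^N\qquad(t\ge2\ell+h).
\]
Start from $\|D_t\|_1\le2$ and iterate $2N$ times. This proves the claim with
$T=2\ell+(2N+1)h$.
\end{proof}

Fix these $\theta$ and $T$, and put $\eta=\ka^{N/2}$. The main result of this
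section is the following; it is proved in Section \ref{SecProofBounds}.

\begin{theorem}\label{ThmBounds}
We have
\begin{itemize}
\item[{[LB]}] $\dim\Bad(\e)\ge mn+\lambda^{-1}\log\theta-O(\eta)$,
\item[{[UB]}] $\dim\Bad^*(\e)\le mn+\lambda^{-1}\log\theta+O(\eta)$.
\end{itemize}
\end{theorem}

\noindent Integrating Proposition \ref{PropTheta} gives
$P_{t+1}=\theta P_t+O(\ka^N)$ for $t\ge T$. Moreover
$P_t\ge1-a_1\ka t\ge\frac12$ for $t\le\ka^{-1/2}$. As $N$ is arbitrary, Theorem
\ref{ThmBounds} implies Theorem \ref{ThmEscape}.

\subsection{From lattices to matrices}
The sets $\Bad(\e)$ and $\Bad^*(\e)$ are invariant under integer translations,
so we work in $U=[0,1)^{mn}$. Lebesgue measure is denoted by $|\cdot|$. For an
integer $t\ge0$ we use three partitions of $U$.
\begin{itemize}
\item A \emph{$t$-box} is a product of half-open dyadic intervals of lengths
$2^{-\lfloor(r_i+s_j)t/\log2\rfloor}$. The $t$-boxes generate a $\sigma$-algebra
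$\cF_t$.
\item A \emph{$t$-segment} is obtained from a $t$-box by fixing all entries
except $A_{11}$. Let $\cG_t\supset\cF_t$ be the $\sigma$-algebra of Borel unions
of $t$-segments.
\item A \emph{$t$-cube} is a half-open dyadic cube of side
$2^{-\lfloor\lambda t/\log2\rfloor}$. It is a union of $t$-segments.
\end{itemize}
A $t$-box is \emph{good} if it contains some $A$ such that $g_t\Lambda_A$ has no
nonzero vector shorter than $\ka$.

Let $E_j^+$ be the union of the $(j+\ell)$-boxes which meet
$\{A:\Lambda_A\in O_j\}$, and $E_j^-$ the union of those contained in this set.
If $A$ and $A'$ lie in the same $(j+\ell)$-box, then
$g_j\Lambda_{A'}=u_Bg_j\Lambda_A$ with $\|B\|\le2\ka^{N+1}$. Hence, by
\eqref{Boundary},
\begin{equation}\label{Shell}
 A\in E_j^+\setminus E_j^-\ \Longrightarrow\ g_j\Lambda_A\in\Sigma(\delta_0),
 \qquad\delta_0=2C\ka^{N+1}.
\end{equation}
Also, if $A\in E_j^+$, then \eqref{System} with $2\e$ in place of $\e$ has a
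solution with $e^j\le\|q\|_s<e^{j+1}$. There are $O(e^j)$ such $q$, and for each
of them $Aq$ is uniformly distributed modulo $\Z^m$. Therefore
\begin{equation}\label{Initial}
 |E_j^+|\ll\ka .
\end{equation}

Let $(E_j)$ be either of the sequences $(E_j^\pm)$, and put
\[
 \varphi_t=\prod_{j=t}^{t+T}(1-\one_{E_j})-\theta\prod_{j=t}^{t+T-1}(1-\one_{E_j}).
\]
Let $Z_t(A)$ be the average of $\varphi_t$ over the $(t+\ell)$-segment
containing $A$. The function $Z_t$ is measurable with respect to both
$\cG_{t+\ell}$ and $\cF_{t+T+\ell}$.

\begin{lemma}\label{LemTransfer}
There is a positive integer $G\ll L$ such that $\int_Q|Z_t|\ll\ka^N|Q|$ for all
$t\ge G$ and all good $(t-G)$-boxes $Q$.
\end{lemma}

\begin{proof}
Put $f=\one_{S_{T+1}}-\theta\one_{S_T}$ and
$\Xi[\delta]=\sum_{j=0}^T\one_{\Sigma(\delta)}\circ g_j$. By \eqref{Shell},
$|\varphi_t(A)-f(g_t\Lambda_A)|\ll\Xi[\delta_0](g_t\Lambda_A)$. Replacing $f$ by
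$\cM_{2\ell}f$ amounts to averaging over shifts of $A_{11}$ of size at most
$e^{-\lambda(t+2\ell)}$. This changes the mean of $f(g_t\Lambda_A)$ over a
$(t+\ell)$-segment by $O(e^{-\lambda\ell})=O(\ka^N)$. Hence
\[
 \int_Q|Z_t|\ll\int_Q\psi(g_t\Lambda_A)\,dA+\ka^N|Q|,\qquad
 \psi=|\cM_{2\ell}f|+\Xi[\delta_0].
\]
Let $\delta=\delta_0e^{-2T}$. By \eqref{Boundary} and the sentence after it,
there is a constant $C'$ such that $\psi(\Lambda)\ll\psi'(z\Lambda)$ for all
$z\in\cB(\delta)$, where
\[
 \psi'=|\cM_{2\ell}f|+\cM_{2\ell}\Xi[C'\delta_0]+\Xi[C'\delta_0].
\]
Thus $\psi\ll\psi'_\delta$. By Proposition \ref{PropTheta},
$\int\psi'_\delta\,d\mu\ll\ka^N+T\delta_0\ll\ka^N$. Moreover
$\|\psi'_\delta\|_{C^{k_0}}\le\ka^{-O(1)}$.

Choose $A_0\in Q$ as in the definition of a good box. As $A$ ranges over $Q$, we
have $g_t\Lambda_A=g_Gu_Bg_{t-G}\Lambda_{A_0}$, where $B$ ranges over a box
which contains $0$ and has sides in $[1,2)$. Majorize the indicator of this box
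by boundedly many translates of a fixed bump function. A bounded translation of
$B$ changes the length of a shortest vector by a bounded factor. So [EE] bounds
the mean of $\psi'_\delta(g_t\Lambda_A)$ over $Q$ by
$O(\ka^N+\ka^{-O(1)}e^{-\gamma G})$, provided $G/L$ is large. Take $G$ to be a
sufficiently large multiple of $\lceil L\rceil$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmBounds}}\label{SecProofBounds}
We make two elementary observations. First, let $Y_t\subset U$ satisfy
$Y_{t+1}\subset Y_t\setminus E_t$, and put
\[
 Y_t'=Y_t\setminus(E_t\cup\dots\cup E_{t+T-1}),\qquad
 R_t=Y_t\setminus(E_t\cup Y_{t+1}).
\]
The sets $Y'_t$ decrease, and $Y_{t+T}\subset Y_t'\subset Y_t$. Since
$\theta\one_{Y'_t}+\one_{Y_t}\varphi_t$ is the indicator of
$Y_t\setminus(E_t\cup\dots\cup E_{t+T})$,
\begin{equation}\label{Step}
 \theta\one_{Y'_t}+\one_{Y_t}\varphi_t-\one_{R_t}\ \le\ \one_{Y'_{t+1}}\ \le\
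 \theta\one_{Y'_t}+\one_{Y_t}\varphi_t .
\end{equation}
Second, put $\theta_+=\theta+2\eta$ and $D=2T+G+\ell$. If $0\le v_t\le V$ for
all $t\ge t_*-D$, then by induction
\begin{equation}\label{Delay}
 v_{t+1}\le\theta v_t+\eta v_{t-D}\ \ (t\ge t_*)\quad\Longrightarrow\quad
 v_t\le2V\theta_+^{\,t-t_*}\ \ (t\ge t_*-D).
\end{equation}

\subsubsection{Proof of the lower bound {\rm[LB]}}
Take $E_j=E_j^+$. Let $F_t=\{|Z_t|>\eta\}$ for $t\ge G$, and $F_t=\emptyset$ for
$t<G$. Put $\theta_-=\theta-(4C_1+1)\eta$, where $C_1$ is the constant in
\eqref{LowerStep} below. Suppose that $\dim\Bad(\e)<\beta$ for some $\beta>0$
with
\begin{equation}\label{Beta}
 \beta<mn+\frac{\log\theta_+}{\lambda}-\frac{\log(\theta_+/\theta_-)}{\lambda_0}.
\end{equation}
The right side is $mn+\lambda^{-1}\log\theta+O(\eta)$, so it suffices to reach a
contradiction.

Cover $\Bad(\e)\cap\overline U$ by open sets with
$\sum\operatorname{diam}^\beta\le1$ and diameters at most $e^{-\lambda\tau_0}$,
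where $\tau_0>G$ is a large integer. Replace each set with diameter in
$(e^{-\lambda(\tau+1)},e^{-\lambda\tau}]$ by the $\tau$-cubes which meet it. For
each $\tau\ge\tau_0$ this gives $O(e^{\lambda\beta\tau})$ cubes. Denote their
union by $K_t$, where $t=\lceil\lambda\tau/\lambda_0\rceil$; then $K_t\in\cF_t$.
Put $K_t=\emptyset$ for all other $t$. Define
\[
 Y_0=U,\qquad Y_{t+1}=Y_t\setminus(E_t\cup F_{t-T}\cup K_t),\qquad v_t=|Y_t'| .
\]
For $t<0$ put $Y_t=U$ and $v_t=1$. Then $Y_t\in\cF_{t+\ell}$ and
$|Y_t|\le v_{t-T}$. We will show that no $Y_t$ is empty. A point common to their
closures then lies in $\overline U$ and avoids all the open sets
$\{A:\Lambda_A\in O_j\}$, $j\ge0$, as well as all members of the cover. This is
the desired contradiction.

\smallskip\noindent\emph{The loss due to the cover.} Put
$\tilde Y_t=U\setminus\big(\bigcup_{j<t}E_j\cup\bigcup_{j\le t}F_j\big)$. This
set belongs to $\cG_{t+\ell}$ and contains $Y_{t+T+1}$. Let $I$ be a
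$\tau$-segment with $\tau\ge G$, equipped with one-dimensional Lebesgue measure.
For $t\ge\tau$,
\[
 \int_{I\cap\tilde Y_t}\varphi_t=\int_{I\cap\tilde Y_t}Z_t\le\eta|I\cap\tilde Y_t| .
\]
Apply \eqref{Step} to $(\tilde Y_t)$, and \eqref{Delay} to $|I\cap\tilde Y_t'|$
with $t_*=\tau+D$. We get $|I\cap Y_t|\ll\theta_+^{\,t-\tau}|I|$ for all
$t\ge\tau$. By Fubini's theorem, for $t=\lceil\lambda\tau/\lambda_0\rceil$,
\[
 \theta_-^{-t}\,|Y_t\cap K_t|\ll
 e^{\lambda(\beta-mn)\tau}\,\theta_+^{-\tau}\,(\theta_+/\theta_-)^{\lambda\tau/\lambda_0}.
\]
By \eqref{Beta} this tends to $0$ as $\tau\to\infty$. So, if $\tau_0$ is large,
\begin{equation}\label{CoverLoss}
 |Y_t\cap K_t|\le\tfrac14\eta\,\theta_-^t\qquad\text{for all }t.
\end{equation}

\smallskip\noindent\emph{The other losses.} By \eqref{Short}, every $t'$-box
with $t'\le t$ which meets $Y_t$ is good. It is also contained in
$Y_{t'-\ell}$. Hence Lemma \ref{LemTransfer} gives, for $t\ge G$,
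\[
 \Big|\int_{Y_t}\varphi_t\Big|=\Big|\int_{Y_t}Z_t\Big|\ll\eta^2|Y_{t-G-\ell}|\le\eta^2v_{t-D}.
\]
Together with Markov's inequality, it also gives
$|Y_t\cap F_{t-T}|\ll\eta|Y_{t-T-G-\ell}|\le\eta v_{t-D}$. By \eqref{Step} there
is a constant $C_1$, independent of $\beta$ and of the cover, such that
\begin{equation}\label{LowerStep}
 v_{t+1}\ge\theta v_t-C_1\eta v_{t-D}-|Y_t\cap K_t|\qquad(t\ge G).
\end{equation}

\smallskip\noindent\emph{Induction.} By \eqref{Initial},
$v_G\ge1-O(\ka L)\ge\frac12$. Let $t\ge G$, and suppose that
$v_{j+1}\ge\theta_-v_j$ for $G\le j<t$. Then $v_t\ge\frac14\theta_-^t$. Also
$v_{t-D}\le4v_t$; when $t-D<G$ this follows from $v_{t-D}\le1\le2v_G$. Now
\eqref{CoverLoss} and \eqref{LowerStep} give $v_{t+1}\ge\theta_-v_t$. Thus
$v_t>0$ for all $t$, which proves [LB].\qed

\subsubsection{Proof of the upper bound {\rm[UB]}}
Take $E_j=E_j^-$. For $t_0\in\N$ let $\Omega(t_0)$ be the set of $A\in U$ such
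that, for all integers $j\ge t_0$, $\Lambda_A\notin O_j$ and $g_j\Lambda_A$ has
no nonzero vector shorter than $\ka$. If $A\in\Bad^*(\e)$, each of the finitely
many solutions of \eqref{System} has $Aq\ne p$, since otherwise its multiples
would be solutions too. The corresponding vectors of $g_j\Lambda_A$ therefore
tend to infinity. By \eqref{Short},
$\Bad^*(\e)\cap U\subset\bigcup_{t_0}\Omega(t_0)$.

Fix $t_0$. For $t\ge t_0$ let $Y_t$ be the union of the $(t+\ell)$-boxes which
meet $\Omega(t_0)$, and put $v_t=|Y'_t|$. Then $Y_{t+1}\subset Y_t\setminus E_t$.
For $t\ge t_0+D$, each $(t-G)$-box meeting $Y_t$ is good and is contained in
$Y_{t-G-\ell}$. By Lemma \ref{LemTransfer},
\[
 \int_{Y_t}\varphi_t=\int_{Y_t}Z_t\le O(\eta^2)\,|Y_{t-G-\ell}|\le\eta v_{t-D}.
\]
Now \eqref{Step} and \eqref{Delay} show that $|Y_t|\le C(\ka,t_0)\theta_+^t$.
Since $Y_t$ is a union of $(t+\ell)$-cubes, $\Omega(t_0)$ is covered by at most
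$C'(\ka,t_0)\theta_+^te^{\lambda mnt}$ such cubes. Hence
$\dim\Omega(t_0)\le mn+\lambda^{-1}\log\theta_+$ for every $t_0$, which proves
[UB].\qed

\section{Application: the Asymptotic Expansion}\label{SecExpansion}

From now on constants depend only on the weights, $\E$ denotes integration with
respect to $\mu$, and $T$ is a variable positive integer with $\ka T$ small.

\subsection{Mean values}
For $1\le k<d$ and Borel $F\ge0$ on $(\R^d)^k$, we have
(see \cite{Siegel,Rogers,Schmidt57})
\begin{equation}\label{Siegel}
 \E\sum_{\text{independent}}F(v_1,\dots,v_k)=\int F,\qquad
 \E\sum_{\text{primitive}}F(v_1,\dots,v_k)=\frac{\int F}{\zeta(d)\cdots\zeta(d-k+1)} .
\end{equation}
The first sum is over linearly independent $k$-tuples in the lattice $\Lambda$,
the second over $k$-tuples which extend to a basis of $\Lambda$. A sublattice
$\Delta$ is \emph{primitive} if $\Delta=\Lambda\cap\R\Delta$.

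We need two substitutes for \eqref{Siegel} when $k=d$. Both use Brunn's theorem:
the volume of parallel hyperplane sections of a symmetric convex set is an even
function of the signed distance from the origin, and does not increase with the
distance.

\begin{lemma}\label{LemHyperplane}
Let $B\subset\R^d$ be a symmetric convex body and $\phi\ge0$ a Borel function of
lattices of rank $d-1$. Summing over the primitive sublattices
$\Delta\subset\Lambda$ of rank $d-1$,
\[
 \E\sum_\Delta\phi(\Delta)\,\#\big((\Lambda\setminus\Delta)\cap B\big)
 \le\vol(B)\ \E\sum_\Delta\phi(\Delta).
\]
\end{lemma}

\begin{proof}
Unfold both sums to integrals over $\SL_d(\R)/\Gamma_0$, where $\Gamma_0$ is the
stabilizer of $\Z^{d-1}\times\{0\}$ in $\SL_d(\Z)$. Integrate first along the
compact orbits, for right multiplication, of the unipotent group fixing
$\R^{d-1}\times\{0\}$ pointwise. On such an orbit $\Delta$ is fixed, and
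$\Lambda=\Delta+\Z(v+z)$ with $v$ fixed and $z$ uniform in $\R\Delta/\Delta$.
The mean of $\#((\Lambda\setminus\Delta)\cap B)$ is therefore
\[
 \frac1{\operatorname{covol}\Delta}\sum_{j\ne0}\vol_{d-1}\big(B\cap(\R\Delta+jv)\big).
\]
The hyperplanes are spaced $1/\operatorname{covol}\Delta$ apart, so by Brunn's
theorem this is at most $\vol(B)$.
\end{proof}

\begin{lemma}\label{LemFull}
There are numbers $\varpi_h\ge0$ with $\sum_{h\ge1}\varpi_h=1$ and
$\sum_{h\ge1}\varpi_hh^{1/2}<\infty$ such that the following holds. Let
$\cK\subset M_{d,d}$ be a bounded Borel set such that, for each choice of rows
$2,\dots,d$, the possible first rows form a symmetric convex set. Let $e(\cK)$
be the mean number of nonsingular $M\in\cK$ with all columns in $\Lambda$. Then
\[
 0\le\vol\cK-e(\cK)\le\sum_{h\ge1}\varpi_h\vol\{M\in\cK:|\det M|\le h\}.
\]
\end{lemma}

\begin{proof}
Let $F(u)$ be the measure of $\cK\cap\{\det=u\}$ with respect to the form
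$dM/d(\det)$, so that $F$ is the density of the image of Lebesgue measure on
$\cK$ under $\det$. By Brunn's theorem in the first row, $F$ is even and
non-increasing in $|u|$.

For the Haar measure $dM/d(\det)$ on $\SL_d(\R)$, the covolume of $\SL_d(\Z)$ is
$Z=\zeta(2)\cdots\zeta(d)$, see \cite{Siegel}. The integer matrices of
determinant $k\ne0$ form $\nu(|k|)$ free orbits under left multiplication by
$\SL_d(\Z)$, where $\sum_{k\ge1}\nu(k)k^{-z}=\zeta(z)\zeta(z-1)\cdots\zeta(z-d+1)$.
Right multiplication by such a matrix scales $dM/d(\det)$ by $|k|^{d-1}$. So
unfolding gives
\[
 e(\cK)=\frac1Z\sum_{k\ne0}\nu(|k|)\,|k|^{1-d}F(k).
\]
Define $\varpi_h$ by $Z\sum_hh\varpi_hh^{-z}=\zeta(z+1)\cdots\zeta(z+d-1)$.
Taking $z=1$ and $z=\frac12$ gives the stated properties. Moreover
$\nu(k)k^{1-d}=Z\sum_{h\mid k}h\varpi_h$ for $k\ge1$, so
$e(\cK)=\sum_h\varpi_h\cdot h\sum_{j\ne0}F(hj)$. By monotonicity,
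$\int_{|u|>h}F\le h\sum_{j\ne0}F(hj)\le\int F$.
\end{proof}

\subsection{The terms of rank less than $d$}
Let $\cV$ be the finite set of primitive vectors of $\Lambda$ in $H([0,T))$
whose first nonzero coordinate is positive. Order $\cV$ lexicographically. A
\emph{circuit} is a minimal linearly dependent subset of $\cV$, and a
\emph{broken circuit} is a circuit with its least element removed. Let $N_k$ be
the number of independent $k$-subsets of $\cV$, and $W_k\le N_k$ the number of
$k$-subsets containing no broken circuit.

If $\cV\ne\emptyset$, its least element belongs to no broken circuit. Adding or
removing it pairs off the subsets counted by the $W_k$. This gives Whitney's
identity $\one_{\cV=\emptyset}=\sum_k(-1)^kW_k$, and hence
\begin{equation}\label{Whitney}
 P_T=\sum_{k=0}^d(-1)^k\,\E W_k .
\end{equation}
By \eqref{Siegel} with M\"obius inversion in each vector, and by Lemma
\ref{LemFull},
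\begin{equation}\label{Moments}
 \E N_k=\frac{(a_1\ka T)^k}{k!}\quad(k<d),\qquad \E N_d\ll(\ka T)^d .
\end{equation}

Whether an independent set contains a broken circuit depends only on the
elements of $\cV$ in its span. So $W_k$ is a sum, over the primitive sublattices
$\Delta$ of rank $k$, of a function of $\Delta$. For $1\le k<d$, \eqref{Siegel}
expresses $\E W_k$ as a constant times the integral of this function over the
independent $k$-tuples modulo $\mathrm{GL}_k(\Z)$. The matrix
$\diag(\e_1,\dots,\e_m,1,\dots,1)$ has determinant $\ka$, preserves the order,
and maps the region with $\e=(1,\dots,1)$ onto $H([0,T))$. Therefore
\[
 \E W_k=I_k(T)\,\ka^k\qquad(0\le k<d),
\]
where $I_k(T)\ll T^k$ does not depend on $\e$, and $I_0=1$, $I_1(T)=a_1T$.
Define $b_k(T)\ll T^k$ by the identity of power series
\begin{equation}\label{Cumulants}
 \log\sum_{k<d}(-1)^kI_k(T)z^k=\sum_{k\ge1}b_k(T)z^k .
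\end{equation}
Then \eqref{Whitney} and \eqref{Moments} give
\begin{equation}\label{LogP}
 \log P_T=\sum_{k=1}^db_k(T)\ka^k+(-1)^d\,\E W_d+O\big((\ka T)^{d+1}\big).
\end{equation}

Let $C_*$ be the constant of Theorem \ref{ThmEscape} for $N=d+1$, enlarged so
that $C_*\ge1/\min_k\omega_k$. That theorem forces $b_1,\dots,b_{d-1}$ to be
asymptotically linear in $T$.

\begin{lemma}\label{LemCoeff}
For $1\le k<d$ there is $a_k\in\R$ such that
\[
 b_k(T)-b_k(T+1)=a_k+O\big(T^de^{-(d-k)T/C_*}\big).
\]
Thus $a_k=-\lim b_k(T)/T$. We have $a_1=2^{d-1}/\zeta(d)$, and $a_2>0$ if
$d\ge3$.
\end{lemma}

\begin{proof}
Let $T$ be large and $\ka_T=e^{-T/C_*}$. For $\ka\in[\ka_T,2\ka_T]$, Theorem
\ref{ThmEscape} applies with both $t=T$ and $t=T+1$. Subtracting and using
\eqref{LogP}, we get
\[
 \sum_{k<d}\big(b_k(T)-2b_k(T+1)+b_k(T+2)\big)\ka^k=O\big((\ka_TT)^d\big)
\]
on this interval. All norms on polynomials of degree less than $d$ are
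equivalent, so the $k$th coefficient is $O(T^d\ka_T^{d-k})$. Summation over $T$
gives the first claim. The value of $a_1$ follows from $b_1=-I_1$.

Let $d\ge3$. By \eqref{Moments},
$-b_2\ka^2=(\frac12I_1^2-I_2)\ka^2=\E(N_2-W_2)$. A plane containing $j\ge2$
elements of $\cV$ contributes $\binom j2-(j-1)=\binom{j-1}2$ to $N_2-W_2$. This
function of $j$, extended by $0$ to $j=0,1$, is superadditive. As $\mu$ is
$g_t$-invariant, $-b_2(T)$ is superadditive in $T$. For large $T$ there is a
nonempty open set of pairs $v_1,v_2$ with $v_1,v_2,v_1+v_2\in H([0,T))$, so
$-b_2(T)>0$ by \eqref{Siegel}. Hence $a_2>0$.
\end{proof}

In particular $b_k(T)\ll T$ for $k<d$. Exponentiate \eqref{Cumulants} and
compare the coefficients of $z^{d-1}$ and $z^d$; the latter vanishes. Using
\eqref{Moments}, we obtain
\begin{equation}\label{Consequences}
 \E(N_{d-1}-W_{d-1})\ll\ka^{d-1}T^{d-2},\qquad
 b_d(T)=-\frac{(-a_1T)^d}{d!}+O(T^{d-1}).
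\end{equation}

\subsection{The term of rank $d$}
The logarithm in Theorem \ref{ThmMain} comes from the fact that $d$ independent
lattice vectors have determinant at least $1$ in absolute value.

Let $\alpha=(-r_1,\dots,-r_m,s_1,\dots,s_n)$. The set $H([t,t+1))$ lies in the
box $B_t=\prod_{a=1}^d[-\beta_a(t),\beta_a(t)]$, where
$\beta_i(t)=\e_ie^{-r_it}$ for $i\le m$ and $\beta_{m+j}(t)=e^{s_j(t+1)}$. Note
that $\prod_a\beta_a(t)=e\ka$. For $\mathbf t\in\R^d$ put
\[
 \Phi(\mathbf t)=\max_\sigma\sum_{a=1}^d\alpha_at_{\sigma(a)},
\]
where $\sigma$ runs over the permutations of $\{1,\dots,d\}$. Then
\begin{equation}\label{Det}
 \max_{v_i\in B_{t_i}}|\det(v_1,\dots,v_d)|\asymp
 \max_\sigma\prod_a\beta_a(t_{\sigma(a)})\asymp e^{\Phi(\mathbf t)-L}.
\end{equation}
The function $\Phi$ is symmetric, and for $t_1\ge\dots\ge t_d$ it equals
$\sum_{k<d}\omega_k(t_k-t_{k+1})$.

\begin{lemma}\label{LemIndependent}
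Let $V=L^{d-1}/((d-1)!\,\omega_1\cdots\omega_{d-1})$. There is $V'$, independent
of $T$, such that for $T\ge C_*L$
\[
 \E N_d=(a_1\ka)^d\Big(\frac{T^d}{d!}-TV+V'\Big)+O(\ka^dT^{d-1}).
\]
\end{lemma}

\begin{proof}
For $\mathbf t\in\{0,\dots,T-1\}^d$ let $\rho(\mathbf t)$ be the mean number of
independent $d$-tuples of primitive vectors $v_i\in H_i=H([t_i,t_i+1))$. Then
$\E N_d=\sum_{\mathbf t}\rho(\mathbf t)/(2^dd!)$. By M\"obius inversion,
\[
 \rho(\mathbf t)=\sum_{\mathbf l\in\N^d}\mu_{\rm M}(l_1)\cdots\mu_{\rm M}(l_d)\,e(\cK_{\mathbf l}),
 \qquad \cK_{\mathbf l}=l_1^{-1}H_1\times\dots\times l_d^{-1}H_d ,
\]
where $\mu_{\rm M}$ is the M\"obius function and the factors of
$\cK_{\mathbf l}$ are columns. Lemma \ref{LemFull} applies to $\cK_{\mathbf l}$,
whose volume is $(2^d\ka)^dl^{-d}$ with $l=l_1\cdots l_d$.

For a nonzero polynomial of degree at most $d$ on a box, the subset where its
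modulus is at most $u$ times its maximum has relative volume $O(u^{1/d})$, see
\cite{BrG}. With \eqref{Det} this gives
\[
 \vol\{M\in\cK_{\mathbf l}:|\det M|\le h\}\ll\ka^dl^{-d}\big(hl\,e^{L-\Phi(\mathbf t)}\big)^{1/d}.
\]
As $d\ge2$, the resulting sums over $h$ and $\mathbf l$ converge, and
$\rho(\mathbf t)=(2a_1\ka)^d(1+O(e^{(L-\Phi(\mathbf t))/d}))$. On the other
hand, \eqref{Det} shows that $\rho(\mathbf t)=0$ if $L-\Phi(\mathbf t)$ exceeds
a constant. In all cases, therefore,
\[
 \rho(\mathbf t)=(2a_1\ka)^d\Big(\one_{\Phi(\mathbf t)>L}+O\big(e^{-|\Phi(\mathbf t)-L|/d}\big)\Big).
\]
For each ordering of the coordinates, $\Phi$ is linear and the largest
coordinate has coefficient $\omega_1>0$. So only $O(T^{d-1})$ of the $\mathbf t$
have $\Phi(\mathbf t)$ in a given unit interval. Since $\Phi$ is Lipschitz, it
follows that
\[
 \E N_d=(a_1\ka)^d\vol\{T\ge t_1\ge\dots\ge t_d\ge0:\Phi(\mathbf t)>L\}+O(\ka^dT^{d-1}).
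\]
Put $u_k=t_k-t_{k+1}$. The part of this simplex where $\Phi\le L$ has volume
$\int(T-\sum u_k)\,du$, the integral being over
$\{u\ge0:\sum\omega_ku_k\le L\}$; here we use $T\ge L/\min\omega_k$. This domain
has volume $V$, so the integral has the form $TV-V'$.
\end{proof}

\begin{lemma}\label{LemCircuits}
We have $\E(N_d-W_d)\ll\ka^dT^{d-1}+\ka^{d+1}T^{2d+1}$.
\end{lemma}

\begin{proof}
Consider an independent $d$-subset of $\cV$ which contains a broken circuit.
Either one of its $(d-1)$-subsets contains a broken circuit, or it is part of a
circuit with $d+1$ elements. By Lemma \ref{LemHyperplane}, applied to
$B_0,\dots,B_{T-1}$, and by \eqref{Consequences}, the mean number of subsets of
the first kind is $\ll\ka T\cdot\ka^{d-1}T^{d-2}$.

For the second kind, fix $t_0,\dots,t_d\in\{0,\dots,T-1\}$. It suffices to show
that the mean number of tuples $(v_0,\dots,v_d)$ with $v_i\in\Lambda\cap B_{t_i}$,
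any $d$ of which are independent, is $O(\ka^{d+1}T^d)$. Such a tuple satisfies
$\sum c_iv_i=0$ for a primitive $c\in\Z^{d+1}$ with all $c_i\ne0$. The
determinant of the vectors other than $v_i$ is a nonzero integer multiple of
$c_i$. Writing $\Phi=\Phi(t_1,\dots,t_d)$, we get
\begin{equation}\label{Relation}
 1\le|c_0|\ll\ka e^{\Phi},\qquad 1\le|c_i|\ll e^{dT}\quad(1\le i\le d).
\end{equation}

Fix $c$. Let $Q_c$ be an integer $d\times(d+1)$ matrix whose rows form a basis
of $c^\perp\cap\Z^{d+1}$. Its maximal minors are $\pm c_0,\dots,\pm c_d$. The
matrix $(v_0,\dots,v_d)$ equals $MQ_c$ for a nonsingular $M$ with columns in
$\Lambda$. The conditions $v_j\in B_{t_j}$ say that the $a$th row of $M$ lies in
the symmetric convex body
\[
 K_a=\{\xi\in\R^d:|(\xi Q_c)_j|\le\beta_a(t_j)\text{ for }0\le j\le d\}.
\]
Omitting the condition with index $i$ gives
$\vol K_a\le|c_i|^{-1}\prod_{j\ne i}2\beta_a(t_j)$. Use this with
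$i=\sigma(a)$, where $\sigma$ attains the maximum defining $\Phi$. By Lemma
\ref{LemFull}, the mean number of tuples with relation $c$ is at most
\[
 \prod_a\vol K_a\ll
 \frac{\prod_{j=0}^d\prod_a\beta_a(t_j)}{|c_1\cdots c_d|\prod_a\beta_a(t_{\sigma(a)})}
 \ll\frac{\ka^{d+1}}{|c_1\cdots c_d|\,\ka e^{\Phi}} .
\]
Summing over the range \eqref{Relation} gives $O(\ka^{d+1}T^d)$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMain}}
Let $t\ge C_*L$ be an integer with $t\ll L$. Insert \eqref{Consequences} and
Lemmas \ref{LemIndependent} and \ref{LemCircuits} into \eqref{LogP}. The terms
$(-a_1\ka t)^d/d!$ cancel, and we are left with
\begin{equation}\label{Final}
 \log P_t=\sum_{k<d}b_k(t)\ka^k-(-a_1\ka)^d(tV-V')+O(\ka^dL^{d-1}).
\end{equation}
Now take $T=\lceil2C_*L\rceil$, and average Theorem \ref{ThmEscape} over
$T\le t<2T$. For either of the two sets, $\lambda$ times the codimension equals
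\[
 \frac{\log P_T-\log P_{2T}}{T}+O(\ka^{d+1}).
\]
By Lemma \ref{LemCoeff}, $(b_k(T)-b_k(2T))/T=a_k+O(L^d\ka^{2(d-k)})$ for $k<d$.
Hence, by \eqref{Final}, the last display equals
\[
 \sum_{k=1}^{d-1}a_k\ka^k+(-a_1\ka)^dV+O(\ka^dL^{d-2}).
\]
This proves Theorem \ref{ThmMain}.\qed

\end{document}
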